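\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Kl}{\mathcal{N}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\inte}{\operatorname{int}}

\title[Growth of virtual fibers]{On the growth of virtual fibers\\ in closed hyperbolic $3$--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is shown that the fundamental group of any oriented closed hyperbolic $3$--manifold has $g^{2g+o(g)}$ conjugacy classes of maximal, geometrically infinite surface subgroups of genus at most $g$. This answers a question of Masters. The proof constructs fibered finite covers whose monodromy fixes all but an arbitrarily small fraction of the first cohomology of the fiber.
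\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be an oriented closed hyperbolic $3$--manifold. A \emph{surface subgroup} of $\pi_1(M)$ is a subgroup isomorphic to the fundamental group of a closed orientable surface of genus $\geq2$. It is \emph{maximal} if no other surface subgroup contains it. Every surface subgroup is either quasi-Fuchsian or geometrically infinite. The geometrically infinite ones are exactly the \emph{virtual fibers}, that is, the fiber subgroups of those finite covers of $M$ which fiber over a circle \cite[Theorem 4.1.2]{AFW}.

Masters bounded the number of conjugacy classes of maximal surface subgroups of genus at most $g$ from above by a factorial function of $g$. For certain manifolds he also obtained a lower bound of that type. He then raised the counting problem for the geometrically infinite subgroups \cite[Question 2]{Masters}.

\begin{question}[Masters]\label{question}
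Denote by $i(M,g)$ the number of conjugacy classes of maximal, geometrically infinite surface subgroups of $\pi_1(M)$ of genus at most $g$. How does $i(M,g)$ grow?
\end{question}

For surface subgroups of both kinds together, the count is due to Kahn and Markovi\'c \cite{KM_count}. For large $g$, there are at most $(c_2g)^{2g}$ conjugacy classes and at least $(c_1g)^{2g}$ commensurability classes of genus at most $g$, where $c_1,c_2>0$ depend on $M$. Their lower bound comes from quasi-Fuchsian surfaces, so it gives no information about $i(M,g)$.

Virtual fibers exist by the work of Agol and Wise \cite{Agol_RFRS,Agol_VHC,Wise}. By counting lattice points in the fibered cones \cite{Thurston} of covers with large first Betti number, one sees that $i(M,g)$ outgrows every polynomial. Commensurability of fibrations is studied by Calegari, Sun, and Wang \cite{CSW}. We are not aware of a superexponential lower bound in the literature.

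We show that virtual fibers have the same factorial growth rate as all surface subgroups.

\begin{theorem}\label{main_count}
For every oriented closed hyperbolic $3$--manifold $M$,
$$\lim_{g\to\infty}\frac{\log i(M,g)}{g\log g}=2.$$
The same holds if virtual fibers of genus at most $g$ are counted up to commensurability and conjugacy.
\end{theorem}

The exponent $2$ comes from a structural result, which may be of separate interest.

\begin{theorem}\label{main_Torelli}
For every oriented closed hyperbolic $3$--manifold $M$ and every $\epsilon>0$, some finite cover $M^*$ of $M$ fibers over a circle, with a connected fiber $S$, such that the following hold.
\begin{enumerate}
\item Some homomorphism of $\pi_1(M^*)$ maps $\pi_1(S)$ onto a free product of closed orientable surface groups of total genus at least $(1-\epsilon)\cdot\mathrm{genus}(S)$.
\item The subspace of $H^1(S;\Q)$ fixed by the monodromy has dimension at least $(1-\epsilon)\cdot b_1(S)$.
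\end{enumerate}
\end{theorem}

\subsection*{Ingredients}
A fiber has many finite covers, but they are all commensurable. To obtain new commensurability classes, we use covers of $M^*$ pulled back from the free product in Theorem \ref{main_Torelli}. A fixed surface transverse to a suspension flow lifts to each sheet of such a cover. Adding just one of its lifts to the fibered class hardly changes the genus, and the new fibration remembers the cover. There are enough covers because the free product accounts for almost all of the genus of $S$.

To obtain the free product, we start with a quasi-Fuchsian surface $W$ of large genus, and a subsurface $V_0$ carrying all but two of its handles. We embed in a finite cover a \emph{block}, which is a copy of $V_0\times S^1$ with some $2$--handles replaced by thickened surfaces. Replacing $2$--cells by surfaces, and pinching them back, is the idea behind the virtual domination theorems of Sun \cite{Sun} and Liu--Sun \cite{LS}. They use good pants to build the surfaces. We need to attach surfaces to a subgroup containing the prescribed $\pi_1(W)$, and we do so with separability and Maskit combination.

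It remains to perturb the class of $W$ to a fibered class in a finite cover, without changing it on the blocks. We follow the proof of Agol's virtual fibering criterion \cite{Agol_RFRS}, but allow only cohomology classes that vanish on a given subgroup. This succeeds if that subgroup is disjoint from the sutured manifold to be decomposed. We arrange the disjointness by attaching three auxiliary surfaces.

\subsection*{Organization}
Section \ref{Sec-prelim} states the results we quote. Section \ref{Sec-pages} shows how to attach a surface to a convex cocompact subgroup (Lemma \ref{page}). Section \ref{Sec-block} builds the block (Lemma \ref{block}), and Section \ref{Sec-relative} proves the relative fibering criterion (Lemma \ref{relative}). The two theorems are proved in Section \ref{Sec-proof}. Section \ref{Sec-discussion} lists some questions left open.

\section{Preliminary}\label{Sec-prelim}

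Throughout, $G$ is the fundamental group of an oriented closed hyperbolic $3$--manifold, acting on $\mathbb{H}^3\cup S^2$.

\subsection{Convex cocompact subgroups}\label{Subsec-groups}
For $H\leq G$, we write $\Lambda(H)$ for the limit set and $\Omega(H)$ for its complement in $S^2$. If $H$ is finitely generated and $\Lambda(H)\neq S^2$, then $H$ is convex cocompact, or equivalently, quasiconvex \cite[Chapter 4]{AFW}. Its \emph{Kleinian manifold} $\Kl(H)=(\mathbb{H}^3\cup\Omega(H))/H$ is then compact, orientable, and irreducible.

Every round circle in $S^2$ can be uniformly approximated by limit sets of quasi-Fuchsian surface subgroups of $G$ \cite{KM_surface}. Some finite-index subgroup of $G$ is the fundamental group of a compact special cube complex \cite{BW,Agol_VHC}. Every quasiconvex subgroup of $G$ is separable, and is a retract of a finite-index subgroup \cite{HW}. In particular, a compact core for it embeds in a finite cover. Finite products of quasiconvex subgroups are closed in the profinite topology \cite{Minasyan}.

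\begin{lemma}\label{separation}
Let $H\leq G$ be quasiconvex. Let $\mathcal{E}$ be a finite union of double cosets $LuL'$, with $L$ and $L'$ quasiconvex. If $\mathcal{E}\cap H=\emptyset$, then $\mathcal{E}$ misses some finite-index subgroup containing $H$.
\end{lemma}

\begin{proof}
The set $\mathcal{E}H$ is closed and does not contain $1$. So it misses a finite-index normal subgroup $N$, and $\mathcal{E}$ misses $NH$.
\end{proof}

For a nontrivial $c\in G$, consider the torus $(S^2\setminus\mathrm{Fix}(c))/\langle c\rangle$. A \emph{$c$--annulus} is a compact annulus $A$ in this torus whose preimage $\tilde A$ is connected. The closure of its complement is another $c$--annulus. We call $A$ a \emph{boundary annulus} of a convex cocompact subgroup $H$ if $c\in H$, $\tilde A\subset\Omega(H)$, and the map $A\to\partial\Kl(H)$ is injective. The first Klein--Maskit combination theorem takes the following form; see \cite[VII.C.2]{Maskit} and \cite[Section 8]{Morgan}.

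\begin{theorem}[Maskit]\label{Maskit}
Let $A_1,A_2$ be complementary $c$--annuli. Suppose that they are boundary annuli of nonelementary convex cocompact subgroups $H_1,H_2$, respectively. Then $H=\langle H_1,H_2\rangle$ is convex cocompact and equals $H_1*_{\langle c\rangle}H_2$. The manifold $\Kl(H)$ is obtained from $\Kl(H_1)$ and $\Kl(H_2)$ by identifying $A_1$ with $A_2$. The surfaces $\partial\Kl(H_j)\setminus\inte A_j$ embed in $\partial\Kl(H)$ by the natural projections.
\end{theorem}

We also use the product theorem \cite[Theorem 10.2]{Hempel}. Suppose that a compact connected surface $T$, not a disk or a sphere, lies in the boundary of a compact irreducible $3$--manifold, and that the inclusion is an isomorphism on $\pi_1$. Then the manifold is $T\times[0,1]$, with $T=T\times\{0\}$. Applied on both sides, this gives the same conclusion for a properly embedded two-sided $T$, with $T=T\times\{1/2\}$.

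\subsection{Sutured manifolds and flows}
We refer to \cite{Gabai1} for taut sutured manifolds. Cutting a closed hyperbolic $3$--manifold along an incompressible, norm-minimizing surface yields a taut sutured manifold. Tautness is preserved by decomposition along product disks and along product annuli with essential boundary. A simply connected taut sutured manifold is a product ball.

The next statement is the inductive step in the construction of sutured hierarchies. The decomposing surface is provided by \cite[Lemma 0.7]{Gabai2}, and the complexity by \cite[Section 4]{Gabai1} and \cite[Section 4]{Scharlemann}; see also \cite{Agol_RFRS}.

\begin{theorem}[Gabai, Scharlemann]\label{hierarchy}
Connected taut sutured manifolds $K$ can be assigned a complexity in a well-ordered set, with the following property. For any nonzero $z\in H^1(K;\Z)$, one can decompose $K$ along product disks and along an incompressible surface dual to $z$, so that the result is taut and each of its components has smaller complexity than $K$.
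\end{theorem}

A \emph{flow} on a sutured manifold is given by a nonsingular vector field which points inward along $R_-$, points outward along $R_+$, and is a product near the sutures. Closed manifolds are allowed. A real first cohomology class is \emph{positive} on the flow if it is positive on the asymptotic cycle of every invariant probability measure. On a product sutured manifold with its product flow, this condition is vacuous. Positivity passes to finite covers. On a closed $3$--manifold, an integral class that is positive on a flow is fibered \cite{Schwartzman,Fried}.

\begin{lemma}\label{gluing}
Let $K'$ be obtained from $K$ by a sutured decomposition along $S$. Suppose that $\eta\in H^1(K;\R)$ restricts to a class which is positive on a flow on $K'$.
\begin{enumerate}
\item If $S$ consists of product disks and product annuli, then $\eta$ is positive on a flow on $K$.
\item In general, $K$ has a flow positively transverse to $S$ with the following property. If $\sigma$ is dual to a combination of all the components of $S$ with positive weights, then $\sigma+\delta\eta$ is positive for all small $\delta>0$.
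\end{enumerate}
\end{lemma}

\begin{proof}
In the first case the copies of $S$ lie in the sutures of $K'$. Glue the flow tangentially to $S$. This creates no new invariant measures.

In the second case, glue the exit copy of $S$ to the entrance copy. The invariant measures whose support misses $S$ are those of $K'$, so $\eta$ is positive on them. The class $\sigma$ evaluates as the weighted flux through $S$. It is therefore nonnegative, and it is positive on the compact set of invariant probability measures on which $\eta\leq0$. The assertion follows.
\end{proof}

\section{A curve that bounds inside also bounds outside}\label{Sec-pages}

This section provides the one operation by which all our subgroups are built. A \emph{page} is a compact connected orientable surface of positive genus with connected boundary.

\begin{lemma}\label{page}
Let $H\leq G$ be convex cocompact, and let $T\subset\Kl(H)$ be a properly embedded, $\pi_1$--injective page. Then there are a page $P$ and a convex cocompact subgroup $H'\leq G$ containing $H$, such that $\Kl(H')$ is obtained from $\Kl(H)$ by attaching $P\times[0,1]$. The attaching map identifies $\partial P\times[0,1]$ with a neighborhood of $\partial T$ in $\partial\Kl(H)$.
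\end{lemma}

We first find closed surfaces whose limit sets stay in a prescribed strip.

\begin{lemma}\label{strip}
For every $c$--annulus $A$, there is a quasi-Fuchsian surface subgroup of $G$ which has $A$ as a nonseparating boundary annulus.
\end{lemma}

\begin{proof}
Choose a chain of small round circles in $S^2\setminus(\tilde A\cup\mathrm{Fix}(c))$, in which each circle crosses the next, and the last crosses the $c$--translate of the first. Approximate them by limit sets of quasi-Fuchsian subgroups $L_1,\dots,L_p$. The union $\mathcal{C}$ of these limit sets is connected, meets $c\,\mathcal{C}$, and misses $\tilde A$.

Similarly, choose finitely many small open disks $O_k$, bounded by limit sets of quasi-Fuchsian subgroups $L'_k$. We require that their $\langle c\rangle$--translates cover $\tilde A$, and that their closures miss $\langle c\rangle\,\mathcal{C}$.

Let $\mathcal{E}$ be the set of $u\in G$ such that $u\,\mathcal{C}$ meets some $\partial O_k$. When two limit sets meet, their convex hulls come within distance $1$. By cocompactness, $\mathcal{E}$ is a finite union of double cosets $L'_kuL_j$. It misses $\langle c\rangle$, so by Lemma \ref{separation} it misses a finite-index subgroup $G_1$ containing $c$.

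Let $\Gamma\leq G_1$ be generated by $c$ and the groups $L_j\cap G_1$. Each generator moves $\mathcal{C}$ to a set that meets $\mathcal{C}$, so $\Gamma\mathcal{C}$ is connected. It misses every circle $c^n\partial O_k$ and contains points outside $c^nO_k$. Hence it misses all the disks $c^nO_k$. Its closure is $\Lambda(\Gamma)$, which is therefore connected and disjoint from $\tilde A$.

It follows that $\Gamma$ is convex cocompact, and that the component $\Omega_0$ of $\Omega(\Gamma)$ containing $\tilde A$ is a disk. The stabilizer of $\Omega_0$ in $\Gamma$ contains $c$ and acts cocompactly on $\Omega_0$. It is thus a quasi-Fuchsian surface subgroup. By separability of $\langle c\rangle$, the annulus $A$ embeds in a finite cover of the quotient surface. If it separates there, it lifts to a nonseparating annulus in a double cover.
\end{proof}

We now prove Lemma \ref{page}. A neighborhood of $\partial T$ in $\partial\Kl(H)$ determines an element $c\in H$ and a $c$--annulus $A$, which is a boundary annulus of $H$. Choose the conjugate of $\pi_1(T)$ that has $c$ as its boundary element. The surface $T$ lifts to $\Kl(\pi_1(T))$. By the product theorem, this manifold is $T\times[0,1]$, and $A$ is its boundary annulus $\partial T\times[0,1]$.

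Apply Lemma \ref{strip} to the complementary $c$--annulus $A'$. Removing $\inte A'$ from the resulting closed surface leaves a connected surface $T'$ with two boundary circles. They represent $c$ and a conjugate $ucu^{-1}$. The surface $T'$ lifts to $\partial\Kl(\pi_1(T'))$, and is bordered there by the disjoint boundary annuli $A'$ and $uA'$. By the product theorem, $\Kl(\pi_1(T'))$ is $T'\times[0,1]$, and these two annuli form $\partial T'\times[0,1]$.

Use Theorem \ref{Maskit} to combine $H$ with $\pi_1(T')$ along $A$ and $A'$. The annulus $uA'$ remains a boundary annulus. Use the theorem again to combine the result with $u\pi_1(T)u^{-1}$ along $uA'$ and $uA$. This gives $H'$, with $P=T'\cup T$, and proves Lemma \ref{page}.

\section{A block disjoint from the sutured complement}\label{Sec-block}

In this section we embed the block in a finite cover, together with the surfaces that protect it. Denote by $\Delta$ the closed orientable surface group of genus $2$.

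\begin{lemma}\label{block}
Let $M$ be an oriented closed hyperbolic $3$--manifold, and let $h\geq3$. There is a finite cover $M'$ of $M$ with the following data:
\begin{itemize}
\item disjoint, connected, oriented, closed surfaces $W,\hat F,Z_-,Z_+$, with union $\Sigma$, where $W$ has genus $h+2$;
\item compact connected codimension--$0$ submanifolds $C\subset X$, where $X$ contains $W$, is $\pi_1$--injective, and has convex cocompact fundamental group $H$;
\item a normal subgroup $J$ of $H$ with $H/J\cong\Delta$.
\end{itemize}
They have the following properties.
\begin{enumerate}
\item The group $\pi_1(W)$ maps onto $H/J$, and $J$ contains the image of $\pi_1(C)$.
\item The boundary of $C$ is connected, and $C$ misses $Z_\pm$. For a page $V_0$ of genus $h$, there is a $\pi_1$--surjective map
$$(C,\partial C)\to(V_0\times S^1,\partial V_0\times S^1).$$
The surfaces $C\cap W$ and $C\cap\hat F$ are both dual to the pullback $\psi\in H^1(C;\Z)$ of the generator of $H^1(S^1;\Z)$.
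\item In any finite cover of $M'$, the components of the preimage of $\Sigma$ are nonseparating.
\item Cutting $M'$ along $\Sigma$ and splitting off some products along product annuli leaves a $\pi_1$--injective sutured manifold $K$, whose preimage in any finite cover of $M'$ is taut.
\item No nontrivial element of $J$ is conjugate in $\pi_1(M')$ into the fundamental group of a component of $K$.
\end{enumerate}
\end{lemma}

We describe a model, realize it inside $\pi_1(M)$, and then check the properties.

\subsection{The model}
Any quasi-Fuchsian subgroup has finite-index subgroups of arbitrarily large genus. In the proofs of the main theorems, only arbitrarily large $h$ are needed. Accordingly, \emph{here and below $h$ ranges over the integers $\geq3$ for which $\pi_1(M)$ has a quasi-Fuchsian surface subgroup of genus $h+2$}, and Lemma \ref{block} is asserted for these $h$.

Let $W$ be an oriented closed surface of genus $h+2$. Take a standard rose $x_1,\dots,x_{2h+2}$ for $h+1$ of its handles. Let $V$ be a regular neighborhood of this rose, and let $V_0\subset\inte V$ be a regular neighborhood of the first $2h$ petals. Then $V_0$, $V$, and $W\setminus\inte V$ are pages of genera $h$, $h+1$, and $1$.

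Choose small disjoint disks $D_k\subset\inte V$, centered on the petals $x_k$ away from the base point. They lie in $\inte V_0$ for $k\leq2h$, and miss $V_0$ otherwise. Put $V^\circ=V\setminus\bigcup_k\inte D_k$. Push each $x_k$ off $D_k$ to the left, or to the right, and shrink $V$ toward the resulting rose. This gives embeddings
$$\iota_-,\iota_+\colon V\to\inte V^\circ,$$
isotopic to the identity through embeddings of the pair $(V,V_0)$ into itself.

For any compact oriented surface $F'\supset V^\circ$, define
$$X(F')=(W\times[0,1])\cup(F'\times[0,1]).$$
Here, for every $v\in V$, the point $(v,1)\in W\times\{1\}$ is glued to $(\iota_-(v),0)$, and $(\iota_+(v),1)$ is glued to $(v,0)\in W\times\{0\}$.

The manifold $X(V)$ is obtained from $W\times[0,1]$ by adding a $1$--handle that joins the two sides, and a $2$--handle for each petal. The curves $\iota_\pm(x_k)$ pass on opposite sides of $D_k$. Therefore $D_k\times[0,1]$ is a thickened cocore of the $k$th $2$--handle. Thus $X(V^\circ)$ is $W\times[0,1]$ with one $1$--handle, and its fundamental group is $\pi_1(W)*\langle t\rangle$.

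In $X(V^\circ)$, the curve $\partial D_k\times\{1/2\}$ bounds a one-holed torus $T_k$. It consists of the annulus $x_k\times[0,1]\subset W\times[0,1]$, the annuli $\iota_-(x_k)\times[0,1/2]$ and $\iota_+(x_k)\times[1/2,1]$, and the bigon between $\iota_\pm(x_k)$ at height $1/2$ with $\inte D_k$ removed. It is $\pi_1$--injective, with group $\langle x_k,t\rangle$.

\subsection{Realization}
Realize $\pi_1(W)$ as a quasi-Fuchsian subgroup of $G=\pi_1(M)$. Choose an element of $G$ with one fixed point in each component of $\Omega(\pi_1(W))$, and let $t$ be a high power of it. By Klein combination, $\langle\pi_1(W),t\rangle$ is convex cocompact with Kleinian manifold $X(V^\circ)$.

Apply Lemma \ref{page} to $T_1,\dots,T_{2h+2}$ in turn. We obtain a convex cocompact group $H$ with Kleinian manifold $X=X(F)$, where $F$ is $V$ with each $D_k$ replaced by a page. Let $F_0\subset F$ be the part coming from $V_0$, and put
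$$C=(V_0\times[0,1])\cup(F_0\times[0,1])\subset X.$$

Pinching the pages to disks gives a left homotopy inverse to each $\iota_\pm\colon V\to F$. Hence $X$ is a graph of spaces, and $F\times\{1/2\}$ is a $\pi_1$--injective page in $X$. Lemma \ref{page} now realizes $X(\hat F)$, where the closed surface $\hat F$ is the union of $F$ and another page.

Put $E_\pm=\hat F\setminus\inte\iota_\pm(V)$. The curve $\partial F$ is essential and nonperipheral in $E_\pm$. Choose a one-holed torus $U_\pm\subset\inte E_\pm$ whose boundary $\alpha_\pm$ has distance at least $3$ from $\partial F$ in the curve graph of $E_\pm$. A high power of a pseudo-Anosov map moves any one-holed torus to such a position \cite{MM}.

The surfaces $U_-\times\{0\}$ and $U_+\times\{1\}$ lie in $\partial X(\hat F)$. Push their interiors inward and apply Lemma \ref{page} to each. We obtain pages $P_\pm$, and a Kleinian manifold $Y$ of a convex cocompact subgroup of $G$.

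Put $Z_\pm=U_\pm\cup P_\pm$. Then $Y$ is a union of thickened copies of the four closed surfaces $W,\hat F,Z_-,Z_+$. They are glued, top to bottom and respecting orientations, along four \emph{windows}: two copies of $V$, and $U_-$, $U_+$. Identify each closed surface with its middle level. Choose a finite cover $M'$ in which $Y$ embeds and whose fundamental group retracts onto $\pi_1(Y)$.

\subsection{Properties (1) and (2)}
Pinch the pages of $F$ to disks. This maps $X$ to $X(V)$. The latter is homotopy equivalent to $(W\times[0,1])\cup(V\times[1,2])\subset W\times\R/2\Z$, so we obtain a map $X\to W$ that sends $C$ into $V_0$. Collapsing $V_0$ then gives an epimorphism
$$q\colon H\to\pi_1(W/V_0)=\Delta.$$
Put $J=\ker q$. Property (1) holds by construction. Note also that
\begin{equation}\label{q_injective}
q\text{ is injective on }\pi_1(W\setminus\inte V).
\end{equation}

The pinch sends $(C,\partial C)$ onto a copy of $(V_0\times S^1,\partial V_0\times S^1)$. It has connected point preimages on the boundary, and is surjective on $\pi_1$. Both $C\cap W$ and $C\cap\hat F$ are dual to the circle direction. This gives (2).

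\subsection{Properties (3) and (4)}
Choose a Fuchsian action on the circle for each of the four closed surface groups. A window group inherits two actions. Both uniformize the interior of the same oriented page with a funnel end, so they are conjugate by an orientation-preserving homeomorphism of the circle. The four actions can therefore be assembled, after conjugation, to an action of the graph of groups $\pi_1(Y)$. Extend it to $\pi_1(M')$ by the retraction, and let $e$ be its Euler class.

In any finite cover, each component $\Sigma_j$ of the preimage of $\Sigma$ satisfies $\langle e,[\Sigma_j]\rangle=\chi(\Sigma_j)<0$. This proves (3). By the Milnor--Wood inequality \cite{Wood}, $|\langle e,\cdot\rangle|$ is bounded by the Thurston norm. Hence the preimage of $\Sigma$ is norm-minimizing.

After cutting along $\Sigma$, each window gives a product sutured piece. Let $K$ be what remains when these pieces are split off. Its preimage in any finite cover is taut. Moreover, $K$ is the union of $M'\setminus\inte Y$ and a collar. We see in the next subsection that $\partial Y$ is $\pi_1$--injective, so $K$ is $\pi_1$--injective as well. This gives (4).

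\subsection{Property (5)}
Give the closed surfaces hyperbolic metrics, and represent all subsurfaces with geodesic boundary. The choice of $\alpha_\pm$ implies the following.
\begin{itemize}
\item[$(*)$] The curve $\alpha_\pm$ transversely crosses every closed geodesic in $F\cap E_\pm$ other than $\partial E_\pm$. It also crosses every geodesic arc in $F\cap E_\pm$ which is orthogonal to $\partial E_\pm$ at both ends.
\end{itemize}
Indeed, a counterexample would give an essential, nonperipheral, simple closed curve in $E_\pm$ that can be made disjoint from both $\partial F$ and $\alpha_\pm$. In the case of an arc, use a neighborhood of its union with $\partial E_\pm$.

Let $\mathcal{T}$ be the Bass--Serre tree of $Y$, with vertices for the closed surfaces and edges for the windows. The Bass--Serre tree of $X$ is an $H$--invariant subtree $\mathcal{T}_X\subset\mathcal{T}$. At a $W$--vertex, it contains all the edges. At an $\hat F$--vertex, it contains the edges for those lifts of $\iota_\pm(V)$ which lie in one particular lift of $F$.

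A component $B$ of $\partial Y$ is either a copy of $Z_\pm$, or a union of three \emph{pieces}
$$W\setminus\inte V,\qquad E_\pm\setminus\inte U_\pm,\qquad P_\pm,$$
joined along boundaries of windows. Distinct boundary lines of a lifted piece border distinct lifts of windows. So the tree of pieces of $B$ maps to $\mathcal{T}$ by a locally injective map, and embeds as a subtree $\mathcal{T}_B$. In particular, $B$ is $\pi_1$--injective.

Suppose that a nontrivial $\gamma\in H$ lies in a $\pi_1(Y)$--conjugate of $\pi_1(B)$, and let $\mathcal{T}_B$ be the corresponding subtree. We claim that $\gamma$ is conjugate in $H$ into $\pi_1(W\setminus\inte V)$.

If $\gamma$ is hyperbolic on $\mathcal{T}$, its axis lies in $\mathcal{T}_X\cap\mathcal{T}_B$ and passes through an $\hat F$--vertex. There we find two lifts of $\iota_\pm(V)$, with the same sign, that lie in one lift of $F$ and border one lift of $E_\pm\setminus\inte U_\pm$. By convexity, their common perpendicular lies in both of the latter lifts. This contradicts $(*)$.

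So $\gamma$ is elliptic. It lies in the group of a piece at some vertex $v'$ of $\mathcal{T}_B$. Let $v$ be the $\gamma$--fixed vertex of $\mathcal{T}_X$ closest to $v'$. If $v\neq v'$, then $\gamma$ fixes an edge at $v$ outside $\mathcal{T}_X$, and $v$ is an $\hat F$--vertex. The geodesic axis of $\gamma$ then lies both in the particular lift of $F$ and in the lifted window for that edge. By $(*)$, the window is not $U_\pm$. It is therefore a lift of $\iota_\pm(V)$ inside that lift of $F$. But then the edge belongs to $\mathcal{T}_X$, a contradiction.

Thus $v=v'$. If $v$ is a $W$--vertex, the claim holds. If $v$ is an $\hat F$--vertex, then $(*)$ forces the closed geodesic of $\gamma$ to be $\partial E_\pm$. So $\gamma$ is conjugate in $H$ to a power of $\partial V$, and the claim holds again.

Finally, suppose that an element of $J$ is conjugate in $\pi_1(M')$ into a component of $K$. Since $\partial Y$ is incompressible, it is conjugate in $\pi_1(Y)$ into $\partial Y$. By the claim and (\ref{q_injective}), it is trivial. This proves (5), and with it Lemma \ref{block}.

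\section{Virtual fibering relative to a subgroup}\label{Sec-relative}

In this section we decompose a sutured submanifold in finite covers, using only classes that vanish on a given subgroup.

\begin{lemma}\label{relative}
Let $M'$ be an oriented closed hyperbolic $3$--manifold, and suppose that $G'=\pi_1(M')$ is the fundamental group of a compact special cube complex. Let $H\leq G'$ be convex cocompact, and let $J$ be a normal subgroup of $H$ with $H/J\cong\Delta$.

Let $K\subset M'$ be a $\pi_1$--injective sutured submanifold whose preimage in any finite cover is taut. Suppose that no nontrivial element of $J$ is conjugate in $G'$ into a component of $K$.

Then there are a finite cover $M''$ with $J\leq\pi_1(M'')$, and a class $\eta\in H^1(M'';\Z)$, such that $\eta$ vanishes on $J$ and is positive on a flow on the preimage of $K$.
\end{lemma}

Given a finite-index subgroup $G_0\leq G'$ containing $J$, we define a tower as follows. Call a homomorphism $G_n\to\Z$ \emph{admissible} if it vanishes on $J$. Let $G_{n+1}$ consist of the elements of $G_n$ on which all admissible homomorphisms are even. Then $G_{n+1}$ is a finite-index normal subgroup of $G_n$, and it contains $J$. Denote the corresponding covers by $M_n$. A loop in $M_0$ \emph{lifts forever} if it has a compatible sequence of closed lifts to all the $M_n$.

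\begin{lemma}\label{tower}
One can choose $G_0$ so that every loop in $M_0$ that lifts forever is conjugate in $G'$ into $J$.
\end{lemma}

\begin{proof}
For any group $B$, put $B^{(0)}=B$. Let $B^{(m+1)}$ consist of the elements of $B^{(m)}$ on which all homomorphisms $B^{(m)}\to\Z$ are even. These subgroups are preserved by all endomorphisms of $B$. They have trivial intersection when $B$ is a right-angled Artin group or a closed orientable surface group \cite{KS}. By induction on $m$, any homomorphism $\theta\colon G_n\to B$ that kills $J$ satisfies
\begin{equation}\label{functorial}
\theta(G_{n+m})\leq B^{(m)}.
\end{equation}

Let $\mathcal{X}$ be the universal cover of the special cube complex, and put $\mathcal{X}_n=\mathcal{X}/G_n$. The group $H$ acts cocompactly on a convex subcomplex $\mathcal{Y}\subset\mathcal{X}$ \cite{Haglund_core}. We take the base vertex in $\mathcal{Y}$. A hyperplane of $\mathcal{X}_n$ is \emph{marked} if it is the image of a hyperplane that crosses $\mathcal{Y}$. An edge is marked if its dual hyperplane is.

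Let $\gamma\in G_0$ be nontrivial. It has a combinatorial axis in $\mathcal{X}$ \cite{Haglund_axis}, which projects to a closed edge path $\gamma_0$ in $\mathcal{X}_0$. Suppose that $\gamma_0$ has compatible closed lifts $\gamma_n$ for all $n$.

\smallskip
\noindent\emph{Step 1. For any choice of $G_0$, all edges of $\gamma_0$ are marked.}

Marked edges project to marked edges. So the set of marked edges of $\gamma_n$ is constant from some level $n$ on. Fix this level.

Let $A$ be the right-angled Artin group of $\mathcal{X}_n$. Its generators are the hyperplanes, and two of them commute when they cross. The complex $\mathcal{X}_n$ maps to the Salvetti complex of $A$ by a local isometry \cite{HW}. Let $B\leq A$ be generated by the unmarked hyperplanes. Reading an edge path and deleting the marked letters defines a homomorphism $\theta\colon G_n\to B$. It kills $H\cap G_n$, and hence $J$.

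If $\gamma_n$ has no marked edge, then (\ref{functorial}) shows that it reads the identity of $A$, which is impossible. So we may write the cyclic word of $\gamma_n$ as
$$w=d_1u_1d_2u_2\cdots d_su_s,$$
where the $d_j$ are marked letters and the $u_j$ are words in unmarked letters. Put $p_j=u_1\cdots u_{j-1}\in B$. By (\ref{functorial}), $p_{s+1}=1$. Let $B_j\leq B$ be generated by the unmarked hyperplanes that cross the hyperplane of $d_j$.

By (\ref{functorial}), every vertex of $\mathcal{X}_{n+m}$ has a well-defined position in $B/B^{(m)}$. It is obtained by applying $\theta$ to any path from the base vertex. The edge $d_j$ of $\gamma_{n+m}$ is marked, so it can be reached by a path that runs in the image of $\mathcal{Y}$ and then along the carrier of its hyperplane. Its position thus lies in the image of $B_j$. Comparing two positions gives
\begin{equation}\label{double_coset}
p_j^{-1}p_k\in B_jB_k\,B^{(m)}\qquad\text{for all }j,k,m.
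\end{equation}

Let $\pi_j,\pi_k,\pi_{jk}$ be the standard retractions of $B$ onto $B_j$, $B_k$, $B_j\cap B_k$. Every $y\in B_jB_k$ satisfies
$$y=\pi_j(y)\,\pi_{jk}(y)^{-1}\,\pi_k(y),$$
and conversely this equation implies $y\in B_jB_k$. The retractions preserve $B^{(m)}$. So by (\ref{double_coset}), the element $p_j^{-1}p_k$ satisfies the equation modulo every $B^{(m)}$, and therefore satisfies it in $B$.

Hence the cosets $p_jB_j$ meet pairwise. They span convex subcomplexes of the universal cover of the Salvetti complex of $B$. By the Helly property they have a common point $y$. Since $B_j$ commutes with $d_j$, we obtain in $A$
$$w=\prod_{j=1}^s p_jd_jp_j^{-1}=y\,d_1\cdots d_s\,y^{-1}.$$
All powers of $w$ are geodesic words in $A$, because the axis of $\gamma$ is geodesic and $\mathcal{X}$ embeds convexly. So the length of $w$ is $s$. Thus all edges of $\gamma_n$, and hence of $\gamma_0$, are marked.

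\smallskip
\noindent\emph{Step 2. The choice of $G_0$.}

Since $\mathcal{X}$ is hyperbolic and uniformly locally finite, there is a number $k\geq2$ with the following property \cite{Hagen}. There are no two families of $k$ hyperplanes such that each member of one crosses each member of the other. Put $R=k\dim\mathcal{X}$.

Choose a finite-index subgroup $G_\ast\leq G'$ that contains $H$ and retracts onto $H$. By separability, we may also arrange that
\begin{equation}\label{far}
d(\mathcal{Y},u\mathcal{Y})>2(R+k)\qquad\text{for all }u\in G_\ast\setminus H.
\end{equation}

Let $\mathcal{D}_1,\dots,\mathcal{D}_r$ represent the $H$--orbits of hyperplanes crossing $\mathcal{Y}$. Let $L_a$ be the stabilizer of $\mathcal{D}_a$ in $G_\ast$, which is quasiconvex. Consider the elements $u\in G_\ast$ such that $\mathcal{D}_a$ and $u\mathcal{D}_b$ both cross some edge path of length $R$. They form finitely many double cosets $L_auL_b$. By Lemma \ref{separation}, there is a finite-index subgroup $G_0$, with $H\leq G_0\leq G_\ast$, that misses each of these double cosets which misses $H$.

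Suppose that $u_1\mathcal{D}_a$ and $u_2\mathcal{D}_b$ cross a path of length $R$, where $u_1,u_2\in G_0$. Then $u_1^{-1}u_2=l\,v\,l'$ for some $l\in L_a$, $v\in H$, and $l'\in L_b$. So both hyperplanes cross $u_1l\mathcal{Y}$. In other words, two hyperplanes of $\mathcal{X}$ that are marked at level $0$ and cross a path of length $R$ also cross a common $G_\ast$--translate of $\mathcal{Y}$.

\smallskip
\noindent\emph{Step 3. Conclusion.}

Take a segment of length $R$ in the axis of $\gamma$. By Step 1, its $R$ hyperplanes are marked. At most $\dim\mathcal{X}$ of them cross pairwise, so some $k$ of them are pairwise disjoint. By Step 2, the first and the last of these cross a common $G_\ast$--translate $\mathcal{Y}'$ of $\mathcal{Y}$. Hence all $k$ of them cross $\mathcal{Y}'$.

Any hyperplane separating $\mathcal{Y}'$ from the convex hull of the segment crosses these $k$ hyperplanes. So there are fewer than $k$ separating hyperplanes, and the segment lies within distance $R+k$ of $\mathcal{Y}'$.

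By (\ref{far}), overlapping segments determine the same translate $\mathcal{Y}'$. Therefore $\gamma$ preserves $\mathcal{Y}'$, and is conjugate in $G_\ast$ to some $\gamma'\in H$. Compose the retraction $G_\ast\to H$ with $H\to H/J\cong\Delta$. Every $G_m$ contains a $G_0$--conjugate of $\gamma$. By (\ref{functorial}), the image of $\gamma'$ lies in every $\Delta^{(m)}$, and so it is trivial. Thus $\gamma'\in J$.
\end{proof}

We now prove Lemma \ref{relative}, using the tower of Lemma \ref{tower}. Start with the preimage of $K$ in $M_0$, and proceed as follows.

At level $n$, we have a taut, $\pi_1$--injective sutured submanifold of $M_n$. Suppose that some admissible class $z$ is nonzero on one of its components. Then apply Theorem \ref{hierarchy} to every component on which $z$ is nonzero. This can be repeated only finitely often, since complexities decrease. When it stops, all admissible classes vanish on all components. Each component then lifts homeomorphically to $M_{n+1}$. Take the full preimage and pass to level $n+1$.

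We claim that at some level all components are simply connected. Otherwise, K\"onig's lemma gives an infinite sequence of non-simply-connected components, each obtained from the previous one by decomposition or by lifting. Only finitely many steps in the sequence are decompositions. So some component lifts homeomorphically through all later levels. A nontrivial loop in it projects to a loop in $M_0$ that lifts forever and lies over $K$. This contradicts Lemma \ref{tower} and the hypothesis on $K$.

Let $M''=M_n$ be a level at which all components are simply connected, hence product balls. Lift all the earlier decompositions to $M''$. We obtain a hierarchy of the preimage of $K$. Each step consists of product disks, or of a surface dual to the restriction of a class in $H^1(M'';\Z)$ that vanishes on $J$.

Start with the product flow on the balls and the class $0$. Apply Lemma \ref{gluing} backward through the hierarchy, taking $\delta$ rational and clearing denominators. This produces the required flow and class $\eta$, and proves Lemma \ref{relative}.

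\section{Proof of the main theorems}\label{Sec-proof}

Both theorems are deduced from the following lemma. Recall that $h$ ranges over an unbounded set of integers.

\begin{lemma}\label{efficient}
For each $h$, there is a finite cover $M^*$ of $M$ with the following data:
\begin{itemize}
\item a flow, and a primitive class $\tau\in H^1(M^*;\Z)$ that is positive on it;
\item a connected, nonseparating, closed surface $Z$, positively transverse to the flow;
\item an epimorphism $p\colon\pi_1(M^*)\to Q$, where $Q$ is the free product of $m\geq1$ closed orientable surface groups of genus $h$.
\end{itemize}
They satisfy
\begin{equation}\label{norm_bound}
\|\tau\|_{\Th}\leq m(2h+3).
\end{equation}
Moreover, $p$ kills $\pi_1(Z)$, the class $\tau$ is nonzero on $\pi_1(M^*\setminus Z)$, and the kernel of $\tau$ in $\pi_1(M^*\setminus Z)$ maps onto $Q$.
\end{lemma}

\begin{proof}
Take $M'$ as in Lemma \ref{block}. We may assume that $\pi_1(M')$ is compact special. For this, replace $M$ at the outset by a finite cover with that property, which still leaves an unbounded set of values of $h$. Apply Lemma \ref{relative} to obtain $M''$ and $\eta$.

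The subgroup $H\cap\pi_1(M'')$ contains $J$, and has some finite index $d$ in $H$. The corresponding $d$--fold cover of $X$ is a component of the preimage of $X$ in $M''$. By Lemma \ref{block}(1), the preimage of $W$ in this component is a connected surface $W''$, with
$$-\chi(W'')=d(2h+2).$$
Also, $C$ has $d$ disjoint homeomorphic lifts in this component. Their fundamental groups map into $J$, so $\eta$ vanishes on all of them.

Let $\Sigma''$ be the full preimage of $\Sigma$. By Lemma \ref{gluing}, the flow on the preimage of $K$ extends to a flow on $M''$ that is positively transverse to $\Sigma''$. We identify surfaces with their dual classes. For rational $0<\varepsilon<1$, and for all sufficiently small rational $\delta>0$, the class
$$\tau''=(1-\varepsilon)[W'']+\varepsilon\big([\Sigma'']-[W'']\big)+\delta\eta$$
is positive on this flow. Choose $\varepsilon$, and then $\delta$, so small that $\|\tau''\|_{\Th}\leq d(2h+3)$.

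On each of the $d$ lifts of $C$, the class $[W'']$ restricts to $\psi$. The class $[\Sigma'']-[W'']$ also restricts to $\psi$, because the only other part of $\Sigma''$ meeting the lift lies over $\hat F$. Hence $\tau''$ restricts to the integral class $\psi$ on each lift.

Let $M^*\to M''$ be the cyclic cover corresponding to the kernel of $\tau''\colon\pi_1(M'')\to\Q/\Z$, and let $D$ be its degree. The pullback $\tau$ of $\tau''$ is integral, and positive on the lifted flow. The $d$ lifts of $C$ lift to $m=dD$ disjoint copies $C_1,\dots,C_m$, and $\tau$ restricts to $\psi$ on each. In particular, $\tau$ is primitive. Also $\|\tau\|_{\Th}\leq D\|\tau''\|_{\Th}$, which gives (\ref{norm_bound}).

By Lemma \ref{block}(2), each $C_j$ maps to the closed surface $V_0/\partial V_0$ of genus $h$, with $\partial C_j$ going to the base point. Send the rest of $M^*$ to the base point. This defines a map to a wedge of $m$ such surfaces, and hence a homomorphism $p\colon\pi_1(M^*)\to Q$.

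Let $Z$ be a component of the preimage of $Z_+$. It is nonseparating and misses every $C_j$, so $p$ kills $\pi_1(Z)$. Since the $\partial C_j$ are connected, the complement of $Z\cup\bigcup_j\inte C_j$ is connected. Join the base point to each $C_j$ through this complement. The loops in $C_j$ on which $\psi$ vanishes then map onto the $j$th factor of $Q$. Finally, $\tau$ is nonzero on $C_1\subset M^*\setminus Z$.
\end{proof}

\subsection*{Proof of Theorem \ref{main_Torelli}}
The class $\tau$ is fibered and primitive. Its fiber $S$ is connected, and by (\ref{norm_bound}),
$$b_1(S)=\|\tau\|_{\Th}+2\leq m(2h+5).$$
The group $\pi_1(S)=\ker\tau$ maps onto $Q$, whose factors have total genus $mh$. So $H^1(Q;\Q)$, of dimension $2mh$, injects into $H^1(S;\Q)$. Its image consists of restrictions of classes on $M^*$, which the monodromy fixes. Both assertions follow by taking $h$ so large that $2h/(2h+5)\geq1-\epsilon$. \qed

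\subsection*{Proof of Theorem \ref{main_count}}
Let $i'(M,g)$ count virtual fibers of genus at most $g$, up to commensurability and conjugacy in $G=\pi_1(M)$. Every virtual fiber has finite index in a maximal one, whose genus is no larger. Together with the upper bound of \cite{KM_count}, this gives
$$i'(M,g)\leq i(M,g)\leq(c_2g)^{2g}$$
for large $g$. It remains to bound $i'(M,g)$ from below. Fix $h$, take the data of Lemma \ref{efficient}, and put $G^*=\pi_1(M^*)$.

Let $P\leq Q$ be a subgroup of index $n$. Let $M_P\to M^*$ be the cover corresponding to $G_P=p^{-1}(P)$. Since $p$ kills $\pi_1(Z)$, the surface $Z$ lifts homeomorphically to $M_P$. Fix a path from the base point to $Z$, and let $Z_P$ be the lift it determines. Put
$$\omega_P=\tau+[Z_P]\in H^1(M_P;\Z).$$
As $Z_P$ is positively transverse to the lifted flow, $\omega_P$ is positive on that flow, and hence fibered. Its kernel $\Pi_P$ is a virtual fiber, whose genus $g_P$ satisfies
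\begin{equation}\label{genus_bound}
2g_P-2\leq\|\omega_P\|_{\Th}\leq nm(2h+3)+|\chi(Z)|.
\end{equation}

Denote by $\mathrm{Comm}(\Pi_P)$ the commensurator of $\Pi_P$ in $G$. We claim that
\begin{equation}\label{commensurator}
\mathrm{Comm}(\Pi_P)\cap G^*=G_P.
\end{equation}
The group $G_P$ normalizes $\Pi_P$, so only one inclusion needs proof.

Let $\bar M\to M^*$ be the regular cover corresponding to the normal core of $G_P$. Let $\Phi$ be its deck group, and let $\Phi_P\leq\Phi$ be the image of $G_P$. The lifts $Z_\sigma$ of $Z$ to $\bar M$ are indexed by $\sigma\in\Phi$, and are permuted freely. Their complement is connected, because $\pi_1(M^*\setminus Z)$ maps onto $Q$. Hence the classes $[Z_\sigma]$ are linearly independent. The pullback of $\omega_P$ is
$$\bar\omega=\tau+\sum_{\sigma\in\Phi_P}[Z_\sigma].$$

Suppose that $u\in G^*$ commensurates $\Pi_P$, and let $\bar u\in\Phi$ be its image. Then $\bar\omega$ and its translate by $\bar u$ have commensurable kernels, so they are proportional. Evaluate both on a loop that misses all the $Z_\sigma$ and has nonzero $\tau$--value. This shows that they are equal. By linear independence, $\bar u\,\Phi_P=\Phi_P$. Thus $u\in G_P$, which proves (\ref{commensurator}).

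If $\Pi_{P'}$ is commensurable with a conjugate of $\Pi_P$, then $\mathrm{Comm}(\Pi_{P'})$ is a conjugate of $\mathrm{Comm}(\Pi_P)$. The latter group has index at most $n[G:G^*]$ in $G$, and so has at most that many conjugates. By (\ref{commensurator}), the commensurator determines $P'$. Hence each class counted by $i'$ contains $\Pi_P$ for at most $n[G:G^*]$ subgroups $P$ of index $n$.

Next we count these subgroups. By the Frobenius formula, a closed orientable surface group of genus $k\geq1$ has at least $(n!)^{2k-1}$ homomorphisms to the symmetric group on $n$ letters. Send the two generators of one handle of $Q$ to a fixed $n$--cycle and to the identity, and let the remaining generators vary. This gives at least $(n!)^{m(2h-1)-2}$ transitive actions. Each subgroup of index $n$ arises from $(n-1)!$ transitive actions. So $Q$ has at least
$$(n!)^{m(2h-1)-3}\geq(n!)^{m(2h-4)}$$
subgroups of index $n$.

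Given a large $g$, let $n$ be the largest integer for which the right-hand side of (\ref{genus_bound}) is at most $2g-2$. Then
$$i'(M,g)\geq\frac{(n!)^{m(2h-4)}}{n\,[G:G^*]},\qquad n=\frac{2g}{m(2h+3)}+O(1).$$
Stirling's formula gives
$$\liminf_{g\to\infty}\frac{\log i'(M,g)}{g\log g}\geq2\cdot\frac{2h-4}{2h+3}.$$
Since $h$ can be arbitrarily large, the theorem follows. \qed

\section{Further discussion}\label{Sec-discussion}

Theorem \ref{main_count} determines $\log i(M,g)$ up to an error of $o(g\log g)$. For all surface subgroups, the bounds in \cite{KM_count} have error $O(g)$. Our argument does not reach that precision, because we have no control of $m$ or of the genus of $Z$ as $h$ grows. In particular, it does not decide whether most maximal surface subgroups are quasi-Fuchsian.

Taking $\epsilon=0$ in Theorem \ref{main_Torelli}(2) would mean that $M$ virtually fibers with monodromy in the Torelli group. Whether this always happens is a question attributed to Church. Our method does not settle it. It gives no information about the cohomology of the fiber that does not come from the blocks, and the last perturbation in Lemma \ref{efficient} adds genus there.

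We have treated only closed manifolds. For a cusped manifold, virtual fibers are punctured surfaces with free fundamental group, and an analogue of Theorem \ref{main_count} would need control of the blocks near the cusps.

\end{document}
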